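\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\Lg}{{\mathfrak g}}
\newcommand{\Lb}{{\mathfrak b}}
\newcommand{\Ln}{{\mathfrak n}}
\newcommand{\Lp}{{\mathfrak p}}
\newcommand{\Lt}{{\mathfrak t}}
\newcommand{\tk}{{\mathbf k}}
\DeclareMathOperator{\Hom}{Hom}
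\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Kos}{Kos}

\begin{document}
\title[Cotangent bundles of flag varieties]{Cotangent bundles of flag varieties in arbitrary characteristic: cohomology vanishing and tilting bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a parabolic subgroup of a split semisimple group $G$. We prove that nef line bundles on $T^*(G/P)$ have no higher cohomology, over $\bZ$ and therefore in every characteristic. We also construct a tilting generator on $T^*(G/P)$ over $\bZ$. In particular, the Springer resolutions attached to the dual of the Lie algebra of $G$ are rational resolutions of their affinizations, with no restriction on the characteristic.
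\end{abstract}
\maketitle

\section{Introduction}
Fix a split simply connected semisimple group scheme $G$ over $\bZ$, with Lie algebra $\Lg$ and dual $\Lg^*$. Choose a split maximal torus $T$ and a Borel subgroup $B\supset T$, and write $\Lb=\Lt\oplus\Ln$ for the Lie algebra of $B$. Let $\Lambda$ be the character group of $T$ and $W$ the Weyl group. We call the weights of $\Lg/\Lb$ positive, and denote their half sum by $\rho$. The line bundle $\cO(\lambda)$ on $\cB=G/B$ is then nef exactly when $\lambda$ is dominant. For a parabolic subgroup $P\supset B$, with Lie algebra $\Lp$, let $\Lambda_P\subset\Lambda$ be its character group and $\Lambda_P^+$ the set of dominant elements in $\Lambda_P$. Consider
$$X_P=T^*(G/P)=\{(gP,\xi)\in G/P\times\Lg^*\mid \xi(\Ad(g)\Lp)=0\},\qquad \pi_P:X_P\to\Lg^*.$$
Over an algebraically closed field, $\pi_B$ is the Springer map onto the nilpotent elements of $\Lg^*$. For classical groups in characteristic 2, Xue \cite{X1} classified the orbits in its image and described the $l$-adic direct image of the constant sheaf; the remaining coadjoint orbits are classified in \cite{X2}. This paper is about the coherent direct images.

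We prove (Theorem \ref{thm-van}) that over any commutative ring
\begin{equation}\label{eq-main}
H^i(X_P,\cO(\lambda))=0\qquad\text{for all }P,\text{ all }\lambda\in\Lambda_P^+\text{ and all }i>0.
\end{equation}
Equivalently, $S^n\cT\otimes\cO(\lambda)$ has no higher cohomology on $G/P$ for any $n\geq0$, where $\cT$ is the tangent bundle. We also show (Theorem \ref{thm-tilt}) that $X_P$ carries a tilting generator defined over $\bZ$. Thus the noncommutative Springer resolution and its parabolic versions exist in every characteristic. Consequences for singularities are given in Section \ref{sec-sing}.

In characteristic 0, \eqref{eq-main} is due to Hesselink \cite{He} for $P=B$ and $\lambda=0$, and to Broer \cite{Br1,Br2} in general. In characteristic $p$, Andersen and Jantzen \cite{AJ} obtained a range of cases with $P=B$, and Mehta and van der Kallen \cite{MK} treated type $A$. Kumar, Lauritzen and Thomsen \cite{KLT} proved \eqref{eq-main} when $p$ is good and either $P=B$ or $\cO(\lambda)$ is ample on $G/P$; see also \cite{Th} and \cite[Chapter 5]{BK}. They transport a Frobenius splitting by means of a Springer isomorphism, which is not available for bad $p$. To our knowledge, \eqref{eq-main} was open for bad $p$ even when $P=B$ and $\lambda=0$, and for general $P$ and $\lambda=0$ even when $p$ is good. Tilting generators were constructed by Bezrukavnikov and Mirkovi\'c \cite{BM} for $P=B$ over $\bZ[1/h!]$, where $h$ is the Coxeter number. For general $P$ they are known in characteristic 0 and in large characteristic \cite{Ka,BL}.

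Our proof does not use a Frobenius splitting of $X_P$. For $P=B$, differential operators on $\cO((p-1)\rho)$ deform $\Fr_*\cO_{X_B}$ to a bundle which is trivial near the zero section. This triviality is familiar from \cite{BMR}. We observe that it forces any higher cohomology to grow under Frobenius faster than its support allows. The reflection functors of \cite{BM,MR} then produce enough objects without higher extensions. We carry these to $X_P$, using a Bott--Samelson resolution to control the extensions, and deduce \eqref{eq-main} by taking traces.

We write $D(Y)$ for the bounded derived category of coherent sheaves on $Y$. Inverse images, direct images and tensor products are derived, and we often omit the inverse image of a vector bundle from the notation.

\section{Full flag varieties}\label{sec-full}
This section establishes \eqref{eq-main} for $P=B$. Until Corollary \ref{cor-Z} we work over an algebraically closed field $\tk$ of characteristic $p>0$. Put $X=X_B$, $\pi=\pi_B$ and $N=\dim\cB$, so that $\dim X=2N$. The superscript $(1)$ denotes Frobenius twist.

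\subsection{}\label{ssec-D}
Let $L=\cO((p-1)\rho)$, and let $D_L$ be the sheaf of crystalline differential operators on $L$. It is filtered by order, with $\gr D_L=S\cT_\cB$. We recall the following facts from \cite[Sections 1 and 2]{BMR}. The $p$-curvature map identifies $S\cT_{\cB^{(1)}}$ with the centre of $\Fr_*D_L$. The central element attached to a vector field $v$ has order $p$ and symbol $v^p$. In this way $D_L$ becomes a vector bundle $\cD$ of rank $p^{2N}$ on $X^{(1)}$. The action of $D_L$ on $L$ identifies the restriction of $\cD$ to the zero section with $\mathcal{E}nd(\Fr_*L)$.

\begin{lemma}\label{lem-triv}
There is an open neighbourhood $U$ of $0$ in $\Lg^{*(1)}$ such that the vector bundle $\cD$ is trivial on the inverse image of $U$ in $X^{(1)}$.
\end{lemma}
\begin{proof}
Let $\St=H^0(\cB,L)$ be the Steinberg module. By the theorem of Andersen and Haboush, the evaluation map $\St\otimes\cO_{\cB^{(1)}}\to\Fr_*L$ is an isomorphism. Moreover $\St$ is an irreducible $\Lg$-module of dimension $p^N$. Both facts hold for all $p$; see \cite[II.3.18, II.3.19]{Ja}. Hence we can choose $p^{2N}$ elements of the enveloping algebra of $\Lg$ whose images form a basis of $\End(\St)$. They act on $L$ as global differential operators, and so define a map $\cO^{\oplus p^{2N}}\to\cD$. This map is an isomorphism along the zero section, which is the fibre of $\pi^{(1)}$ over $0$ as a set. The locus where it is not an isomorphism is closed. Since $\pi^{(1)}$ is proper, we can take for $U$ the complement of the image of that locus.
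\end{proof}

\subsection{}
Let $M$ be a finitely generated module over a polynomial ring $S$ over $\tk$. We write $\dim M$ for the dimension of its support, with $\dim 0=-\infty$. For an integer $m\geq\max(0,\dim M)$, put
$$e_m(M)=\sum_{\dim S/\mathfrak q=m}\operatorname{length}(M_{\mathfrak q})\,\deg V(\mathfrak q),$$
the sum being over prime ideals. For any good filtration $F_\bullet$ of $M$, relative to the degree filtration of $S$, we have
\begin{equation}\label{eq-hilb}
\dim_\tk F_nM=e_m(M)\,n^m/m!+O(n^{m-1}).
\end{equation}
Fix $i>0$ and set $M(\lambda)=H^i(X,\cO(\lambda))$. This is a finitely generated graded module over $S(\Lg)=\tk[\Lg^*]$.

\begin{lemma}\label{lem-growth}
For any $\lambda\in\Lambda$ we have $\dim M(\lambda)\leq\dim M(p\lambda)$. If $m\geq\max(0,\dim M(p\lambda))$, then
$$e_m(M(p\lambda))\geq p^{2N-m}e_m(M(\lambda)).$$
\end{lemma}
\begin{proof}
Let $S'=\tk[\Lg^{*(1)}]$, which we identify with the subring of $p$-th powers in $S(\Lg)$. Consider the finitely generated $S'$-module
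$$M'=H^i(X^{(1)},\cD\otimes\cO(\lambda)^{(1)}).$$
By Lemma \ref{lem-triv}, over $U$ it is a direct sum of $p^{2N}$ copies of $M(\lambda)^{(1)}$. Every irreducible component of the support of $M(\lambda)^{(1)}$ is a closed cone, so it meets $U$. Therefore $\dim M'\geq\dim M(\lambda)$, and
\begin{equation}\label{eq-lower}
e_m(M')\geq p^{2N}e_m(M(\lambda))\qquad\text{whenever }m\geq\max(0,\dim M').
\end{equation}

On the other hand $\Fr^*\cO(\lambda)^{(1)}=\cO(p\lambda)$, so $M'=H^i(\cB,\cO(p\lambda)\otimes D_L)$. Let $F_nM'$ be the image of the $i$-th cohomology of the subsheaf of operators of order at most $n$. This filtration is exhaustive and vanishes for $n<0$. By the long exact cohomology sequence, $\gr M'$ is a subquotient of
$$\bigoplus_n H^i(\cB,S^n\cT_\cB\otimes\cO(p\lambda))=M(p\lambda).$$
By \ref{ssec-D} it is a subquotient as a graded $S'$-module, where the generators of $S'$ have degree $p$. In particular $\gr M'$ is finitely generated, and $(F_{pn}M')_n$ is a good filtration of the $S'$-module $M'$. For $m\geq\max(0,\dim M(p\lambda))$ we obtain from \eqref{eq-hilb}
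$$\dim_\tk F_{pn}M'\leq\sum_{r\leq pn}\dim_\tk M(p\lambda)_r=p^me_m(M(p\lambda))\,n^m/m!+O(n^{m-1}).$$
Thus $\dim M'\leq\dim M(p\lambda)$ and $e_m(M')\leq p^me_m(M(p\lambda))$. Combine this with \eqref{eq-lower}.
\end{proof}

\begin{proposition}\label{prop-B}
If $\lambda$ is dominant, then $H^i(X,\cO(\lambda))=0$ for all $i>0$.
\end{proposition}
\begin{proof}
Let $Q\supset B$ be the parabolic subgroup such that $\cO(\lambda)$ descends to an ample line bundle on $G/Q$. (If $\lambda=0$, then $Q=G$.) Let $f:X\to G/Q\times\Lg^*$ be the natural proper map and put $\cF=R^if_*\cO_X$. By the Leray spectral sequence and Serre vanishing over the affine base $\Lg^*$,
\begin{equation}\label{eq-leray}
M(n\lambda)=H^0(G/Q\times\Lg^*,\cF\otimes\cO(n\lambda))\qquad\text{for }n\gg0.
\end{equation}

Suppose that $\cF\neq0$. The fibres of $f$ over $\supp\cF$ have positive dimension, so $\dim\supp\cF\leq2N-1$. Let $\Sigma$ be the image of $\supp\cF$ in $\Lg^*$, and let $m=\dim\Sigma$. For large $n$ the sheaf $\cF\otimes\cO(n\lambda)$ is globally generated, so $M(n\lambda)$ has support $\Sigma$ and $e_m(M(n\lambda))>0$.

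Localize at the generic point of an $m$-dimensional component of $\Sigma$. Then $\cF$ becomes a coherent sheaf on a projective scheme over an Artinian local ring, with support of dimension at most $2N-1-m$. Its Hilbert polynomial has at most this degree. Hence \eqref{eq-leray} gives
$$e_m(M(n\lambda))=O(n^{2N-1-m}).$$
But for fixed large $n$, Lemma \ref{lem-growth} gives $e_m(M(p^rn\lambda))\geq p^{r(2N-m)}e_m(M(n\lambda))$ for every $r\geq 0$. These estimates are incompatible as $r\to\infty$.

So $\cF=0$, and $M(p^r\lambda)=0$ for large $r$ by \eqref{eq-leray}. The first assertion of Lemma \ref{lem-growth} now shows that $M(\lambda)=0$.
\end{proof}

\begin{corollary}\label{cor-Z}
Proposition \ref{prop-B} holds over $\bZ$.
\end{corollary}
\begin{proof}
For each $n$, the groups $H^i(\cB_\bZ,S^n\cT\otimes\cO(\lambda))$ are finitely generated. The highest nonzero one commutes with base change, and it remains nonzero modulo some prime. So it has degree $0$.
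\end{proof}

\section{The braid group action}\label{sec-braid}
In this section and the next, all schemes are over $\bZ$. We again write $X=X_B$, and we let
$$X'=\{(gB,\xi)\in\cB\times\Lg^*\mid\xi(\Ad(g)\Ln)=0\},\qquad j:X\hookrightarrow X'.$$
The variety $X'$ is the one used in \cite[Section 5]{X1}. The constructions below follow \cite{Ri,BR,BM,MR}. Corollary \ref{cor-Z} supplies the input which makes them work over $\bZ$ for non-equivariant extension groups.

\subsection{}
Let $\alpha$ be a simple root and $P_\alpha$ the corresponding minimal parabolic subgroup. Put $Y_\alpha=\cB\times_{G/P_\alpha}\cB$. We write $\cO(\mu,\nu)$ for $\cO(\mu)\boxtimes\cO(\nu)$, and $\Delta$ for any diagonal. The ideal of $\Delta$ in $Y_\alpha$ is $\cO(\rho-\alpha,-\rho)$.

Consider the smooth scheme of triples $(B_1,B_2,\xi)$ with $(B_1,B_2)\in Y_\alpha$ and $\xi(\Ln_1)=0$. Since $\Ln_1$ and $\Ln_2$ contain a common subspace of corank one, the condition $\xi(\Ln_2)=0$ defines a divisor $S_\alpha$. We view $S_\alpha$ inside $X'\times X'$. Let $e,h,f$ be the Chevalley generators for $\alpha$. For $B_1=B$ and $B_2=x_\alpha(u)Bx_\alpha(u)^{-1}$, the equation of $S_\alpha$ is
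$$\xi(f+uh-u^2e)=u\,(\xi(h)-u\,\xi(e))=0.$$
Thus $S_\alpha=\Delta+Z_\alpha$, where $Z_\alpha$ is the divisor given by the second factor. It meets $\Delta=X'$ in the zero scheme of a global function, namely $\xi(h)$. This gives exact sequences
\begin{equation}\label{eq-seq1}
\begin{gathered}
0\to\cO_\Delta\to\cO_{S_\alpha}\to\cO_{Z_\alpha}\to0,\\
0\to\cO_{Z_\alpha}(\rho-\alpha,-\rho)\to\cO_{S_\alpha}\to\cO_\Delta\to0.
\end{gathered}
\end{equation}
If we impose $\xi(\Lb_1)=0$, the equation of $Z_\alpha$ becomes $u\,\xi(e)=0$. We obtain a subscheme $Z'_\alpha=\Delta+C_\alpha$ of $X\times X$. Here $C_\alpha$ consists of the triples for which $\xi$ vanishes on the minimal parabolic subalgebra containing $\Lb_1$ and $\Lb_2$. Hence there is an exact sequence
\begin{equation}\label{eq-seq2}
0\to\cO_{C_\alpha}(\rho-\alpha,-\rho)\to\cO_{Z'_\alpha}\to\cO_\Delta\to0.
\end{equation}

A kernel $\mathcal K$ defines the functor $F\mapsto\mathrm{pr}_{2*}(\mathrm{pr}_1^*F\otimes\mathcal K)$. On $D(X')$, let $T_\alpha$ and $R_\alpha$ have kernels $\cO_{Z_\alpha}$ and $\cO_{S_\alpha}$. On $D(X)$, let $T_\alpha$ and $K_\alpha$ have kernels $\cO_{Z'_\alpha}$ and $\cO_{C_\alpha}(\rho-\alpha,-\rho)[1]$. On both categories, let $\theta_\lambda$ be tensor product with $\cO(\lambda)$.

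\begin{theorem}[Bezrukavnikov--Riche {\cite[Section 1]{BR}}]\label{thm-BR}
The functors $T_\alpha$ are autoequivalences of $D(X')$ and of $D(X)$. Up to isomorphism they satisfy the braid relations of $W$, together with
$$T_\alpha\theta_\lambda=\theta_\lambda T_\alpha\ \text{ if }\langle\lambda,\alpha^\vee\rangle=0,\qquad \theta_\lambda=T_\alpha\theta_{\lambda-\alpha}T_\alpha\ \text{ if }\langle\lambda,\alpha^\vee\rangle=1.$$
They therefore define weak actions of the extended affine braid group, and $j^*$ intertwines the two actions.
\end{theorem}

In particular $T_\alpha^{-1}=\theta_{-\rho}T_\alpha\theta_{\rho-\alpha}$. On $X'$ its kernel is the first term of the second sequence in \eqref{eq-seq1}.

\subsection{}
Let $\widetilde W=W\ltimes\Lambda$, with length function $\ell$, and let $\Omega$ be its subgroup of elements of length zero. The extended affine braid group is also generated by elements $T_w$, $w\in\widetilde W$, subject to $T_vT_w=T_{vw}$ whenever $\ell(vw)=\ell(v)+\ell(w)$. For dominant $\lambda$ we have $\theta_\lambda=T_{t_\lambda}$, where $t_\lambda$ is the translation.

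For each simple reflection $s$ of the affine Weyl group, we can write $T_s=bT_\alpha b^{-1}$ with $\alpha$ a simple root of $G$ and $b$ in the extended braid group. Indeed, an affine node is either joined to a finite node by a simple bond, in which case we use the braid relation, or is carried to a finite node by $\Omega$. We call any functor $R=bR_\alpha b^{-1}$ obtained in this way a \emph{reflection functor for $s$}. By \eqref{eq-seq1}, for $F\in D(X')$ there are distinguished triangles
\begin{equation}\label{eq-tri}
F\to RF\to T_sF,\qquad T_s^{-1}F\to RF\to F.
\end{equation}
By \eqref{eq-seq2}, for $F\in D(X)$ there is a distinguished triangle
\begin{equation}\label{eq-triK}
F\to K_\alpha F\to T_\alpha F[1].
\end{equation}

\begin{lemma}\label{lem-Tw}
We have $H^i(X,T_w\cO_X)=0$ for all $w\in\widetilde W$ and $i>0$.
\end{lemma}
\begin{proof}
Each of the two projections $C_\alpha\to X$ is a $\mathbb P^1$-bundle over its image, and $\cO(\rho-\alpha,-\rho)$ has degree $-1$ on the fibres. Hence $K_\alpha\cO_X=0$, and $R\Gamma(K_\alpha F)=0$ for all $F$. By \eqref{eq-triK} we get $T_\alpha\cO_X\cong\cO_X$ and $R\Gamma(T_\alpha F)\cong R\Gamma(F)$. The same then holds for $T_\alpha^{-1}$.

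Multiplying $w$ on either side by a simple reflection $s_\alpha\in W$ multiplies $T_w$ on that side by $T_\alpha^{\pm1}$. So the cohomology of $T_w\cO_X$ depends only on the double coset $WwW$. This coset contains $t_\lambda$ for some dominant $\lambda$, and $T_{t_\lambda}\cO_X=\cO(\lambda)$. Apply Corollary \ref{cor-Z}.
\end{proof}

\begin{definition}
Let $\cC$ be the smallest full subcategory of $D(X)$ which contains $T_w\cO_X[n]$ for all $w\in\widetilde W$ and $n\geq0$, and is closed under isomorphisms, extensions and direct summands.
\end{definition}

\begin{lemma}\label{lem-C}
$\mathrm{(i)}$ If $F\in\cC$, then $H^i(X,F)=0$ for $i>0$.

$\mathrm{(ii)}$ The subcategory $\cC$ is stable under all $T_w$, under $\theta_\lambda$ for dominant $\lambda$, and under all $K_\alpha$.
\end{lemma}
\begin{proof}
Part (i) follows from Lemma \ref{lem-Tw}. For (ii), note that $\cC[1]\subset\cC$ and that $\cC$ is stable under $T_\omega$ for $\omega\in\Omega$. Let $s$ be a simple reflection of the affine Weyl group. We claim that $T_sT_w\cO_X\in\cC$ for all $w$. This is clear if $\ell(sw)>\ell(w)$.

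Otherwise put $F=T_{sw}\cO_{X'}$. Then $j^*F=T_{sw}\cO_X$ and $j^*T_sF=T_w\cO_X$ lie in $\cC$, and we must show that $j^*T_s^2F$ does. Applying $T_s$ to \eqref{eq-tri} gives triangles
$$T_sF\to T_sRF\to T_s^2F,\qquad F\to T_sRF\to T_sF.$$
The second shows that $j^*T_sRF\in\cC$. The first shows that $j^*T_s^2F$ is an extension of $j^*T_sF[1]$ by $j^*T_sRF$. This proves the claim.

Thus $\cC$ is stable under every $T_w$, including $\theta_\lambda$ for dominant $\lambda$. Stability under $K_\alpha$ follows from \eqref{eq-triK}.
\end{proof}

\subsection{}
Let $\cS'$ be the smallest class of objects of $D(X')$ which contains $\cO_{X'}$ and is stable under the reflection functors and under $T_\omega$ for $\omega\in\Omega$. Put $\cS=j^*\cS'$.

\begin{proposition}\label{prop-S}
$\mathrm{(i)}$ If $E\in\cS$, then $E\in\cC$, and $\Hom(E,F[i])=0$ for all $F\in\cC$ and $i>0$.

$\mathrm{(ii)}$ Every $\cO(\lambda)$ lies in the triangulated subcategory of $D(X)$ generated by $\cS$, without taking direct summands.
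\end{proposition}
\begin{proof}
Call $E\in D(X)$ projective if $\Hom(E,F[i])=0$ for all $F\in\cC$ and $i>0$. Extensions of projective objects are projective. By Lemma \ref{lem-C}, the object $\cO_X$ is projective, and $T_w^{-1}E$ is projective whenever $E$ is.

Now suppose that $j^*E'$ is projective and belongs to $\cC$. The same holds for $j^*T_\omega E'$, since $T_\omega=T_{\omega^{-1}}^{-1}$. If $R$ is a reflection functor, the first triangle in \eqref{eq-tri} shows that $j^*RE'\in\cC$, and the second shows that $j^*RE'$ is projective. Part (i) follows by induction.

The triangulated subcategory of $D(X')$ generated by $\cS'$ is stable under the reflection functors and the $T_\omega$. By \eqref{eq-tri} it is stable under all $T_s^{\pm1}$, hence under the whole braid group. So it contains $\theta_\lambda\cO_{X'}$. Applying $j^*$ gives (ii).
\end{proof}

\section{Partial flag varieties}\label{sec-par}
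We now pass from $X$ to $X_P$. Let $I$ be the set of simple roots of the Levi subgroup of $P$, let $2\rho_I$ be the sum of its positive roots, and let $d$ be their number.

\subsection{}
Put $Z=\cB\times_{G/P}X_P$, with its closed embedding $\iota:Z\to X$ and its projection $q:Z\to X_P$. The map $q$ is smooth and projective of relative dimension $d$, with $\omega_q=\cO(-2\rho_I)$. Following \cite{AR}, up to normalization, define
$$\Phi:D(X_P)\to D(X),\quad \Phi(H)=\iota_*q^*H\otimes\cO(-\rho),$$
$$\Psi:D(X)\to D(X_P),\quad\Psi(F)=q_*(\iota^*F\otimes\cO(\rho)\otimes\omega_q)[d].$$
By duality for $q$, the functor $\Psi$ is left adjoint to $\Phi$. Since $q_*\omega_q[d]=\cO$, for $\lambda\in\Lambda_P$ we have
\begin{equation}\label{eq-line}
\Psi(\cO(\lambda-\rho))=\cO(\lambda),\qquad\Phi(H\otimes\cO(\lambda))=\theta_\lambda\Phi(H).
\end{equation}
Let $K_P=\Phi\Psi$. By flat base change, its kernel is
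\begin{equation}\label{eq-kernel}
\cO_{Z\times_{X_P}Z}(\rho-2\rho_I,-\rho)[d].
\end{equation}
For $P=P_\alpha$ this is the kernel of $K_\alpha$. We will show that $K_P$ preserves $\cC$.

\subsection{}
We need a description of $K_P$ which behaves well under composition. It is the associated graded form of the direct image of $\cD$-modules; compare \cite{La}.

By a \emph{correspondence} we mean a smooth projective scheme $Y$ with two smooth morphisms $a,b:Y\to\cB$, of relative dimension $d_Y$. Let $V_Y$ be the vector bundle over $Y$ of triples $(y,\xi,\eta)$ with $\xi\in T^*_{a(y)}\cB$ and $\eta\in T^*_{b(y)}\cB$. It has smooth projections $\tilde a,\tilde b:V_Y\to X$, and it carries the section $\sigma_Y=a^*\xi-b^*\eta$ of the inverse image of $\Omega^1_Y$. Let $\Kos_Y$ be the Koszul complex of $\sigma_Y$, with $\bigwedge^r\cT_Y$ in degree $-r$. On complexes with quasi-coherent cohomology, define
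$$F_Y(F)=\tilde b_*(\tilde a^*F\otimes\Kos_Y\otimes\,\omega_b)[d_Y].$$

Take for example $Y=Y_P=\cB\times_{G/P}\cB$. As $Y_P\to\cB\times\cB$ is a closed embedding, the linear map $\sigma_Y$ is surjective on each fibre. So $\Kos_Y$ resolves the structure sheaf of its kernel, which is the vector bundle $Z\times_{X_P}Z$ over $Y_P$. Also $\omega_b=a^*\cO(-2\rho_I)$. Comparing with \eqref{eq-kernel}, we find
\begin{equation}\label{eq-KF}
K_P\cong\theta_{-\rho}F_{Y_P}\theta_\rho.
\end{equation}

\begin{lemma}\label{lem-comp}
Let $(Y_1,a_1,b_1)$ and $(Y_2,a_2,b_2)$ be correspondences, and let $Y=Y_1\times_\cB Y_2$ be the fibre product along $b_1$ and $a_2$, with $a=a_1$ and $b=b_2$. Then $F_{Y_2}F_{Y_1}\cong F_Y$.
\end{lemma}
\begin{proof}
Let $V=V_{Y_1}\times_XV_{Y_2}$. Its projection $r:V\to V_Y$ is a vector bundle, whose fibre coordinate is the middle covector $\zeta$. Let $\mathcal K$ be the Koszul complex on $V$ of the section $(\sigma_{Y_1},\sigma_{Y_2})$ of $\cN=\Omega^1_{Y_1}\oplus\Omega^1_{Y_2}$. We have $\omega_b=\omega_{b_1}\otimes\omega_{b_2}$ and $d_Y=d_{Y_1}+d_{Y_2}$. So by flat base change and the projection formula, it suffices to prove that $r_*\mathcal K\cong\Kos_Y$.

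Since $b_1$ is smooth, the map $\zeta\mapsto(-b_1^*\zeta,a_2^*\zeta)$ identifies the bundle of middle covectors with a subbundle $\cN'\subset\cN$. The quotient is $\Omega^1_Y$. We have
$$(\sigma_{Y_1},\sigma_{Y_2})=(a_1^*\xi,-b_2^*\eta)+(-b_1^*\zeta,a_2^*\zeta),$$
and the image of this section in $\Omega^1_Y$ is $\sigma_Y$. Hence the inclusion $\bigwedge^\bullet\cT_Y\subset\bigwedge^\bullet\cN^\vee$ is a map of complexes $\Kos_Y\to r_*\mathcal K$. Locally on $V_Y$, choose a complement to $\cN'$. Then $\mathcal K$ is the tensor product of $\Kos_Y$ with the Koszul complex of $\zeta-\zeta_0$, for a section $\zeta_0$ of $r$. The latter complex resolves the structure sheaf of that section. So our map is a quasi-isomorphism.
\end{proof}

\begin{lemma}\label{lem-summand}
Let $s_{\alpha_1}\cdots s_{\alpha_d}$ be a reduced expression for the longest element of the Weyl group of $P$. For each $F\in D(X)$, the object $K_PF$ is a direct summand of $K_{\alpha_d}\cdots K_{\alpha_1}F$.
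\end{lemma}
\begin{proof}
Put $Y=Y_P$ and $Y'=Y_{\alpha_1}\times_\cB\cdots\times_\cB Y_{\alpha_d}$. By \eqref{eq-KF} and Lemma \ref{lem-comp}, it is enough to show that $F_YF$ is a direct summand of $F_{Y'}F$ for every $F$. The Bott--Samelson map $g:Y'\to Y$ is a projective morphism over $\cB\times\cB$, and is an isomorphism over a dense open set $Y^\circ\subset Y$. We have $V_{Y'}=V_Y\times_YY'$. Let $\tilde g:V_{Y'}\to V_Y$ be the projection, and let $n$ be the common relative dimension of $Y$ and $Y'$ over $\bZ$.

On $V_Y$ consider the complex $C_Y=(\Omega_Y^\bullet,\sigma_Y\wedge)$, placed in degrees $0,\dots,n$, and define $C_{Y'}$ in the same way. Contraction gives an isomorphism
$$\Kos_Y\otimes\,\omega_b\cong C_Y[n]\otimes b^*\omega_\cB^{-1},$$
and likewise for $Y'$. By the projection formula, it remains to show that $C_Y$ is a direct summand of $\tilde g_*C_{Y'}$.

Since $g^*\sigma_Y=\sigma_{Y'}$, pulling back differential forms defines a morphism
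$$u:C_Y\to\tilde g_*C_{Y'}.$$
The wedge product identifies $R\mathcal{H}om(C_Y,\omega_Y)$ with $C_Y[n]$, and $R\mathcal{H}om(C_{Y'},\omega_{Y'})$ with $C_{Y'}[n]$; we use the same sign rule for both. Here $\omega_Y$ and $\omega_{Y'}$ are pulled back to $V_Y$ and $V_{Y'}$, and $\tilde g^!\omega_Y=\omega_{Y'}$. So by Grothendieck duality the dual of $u$ is a morphism
$$v:\tilde g_*C_{Y'}\to C_Y.$$
Over $Y^\circ$ the composite $vu$ is the identity. But $C_Y$ is isomorphic to a shift of a line bundle on the integral closed subscheme $Z\times_{X_P}Z$ of $V_Y$. Hence $vu$ is multiplication by a regular function on this subscheme. The function equals $1$ on a dense open set, so $vu=1$.
\end{proof}

\subsection{}
We can now transfer Proposition \ref{prop-S} to $X_P$.

\begin{proposition}\label{prop-ext}
For $E,E'\in\cS$ and $\lambda\in\Lambda_P^+$, we have
$$\Hom(\Psi E',\Psi E\otimes\cO(\lambda)[i])=0\qquad\text{for all }i>0.$$
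\end{proposition}
\begin{proof}
By adjunction and \eqref{eq-line}, this group is $\Hom(E',\theta_\lambda K_PE[i])$. We have $E\in\cC$ by Proposition \ref{prop-S}(i). Lemmas \ref{lem-C} and \ref{lem-summand} show that $\theta_\lambda K_PE\in\cC$. Now apply Proposition \ref{prop-S}(i) to $E'$.
\end{proof}

\begin{theorem}\label{thm-van}
Let $P$ be any parabolic subgroup containing $B$, let $\lambda\in\Lambda_P^+$, and let $R$ be any commutative ring. Then
$$H^i(X_{P,R},\cO(\lambda))=0\qquad\text{for all }i>0.$$
Moreover $H^0(X_P,\cO(\lambda))$ is a free $\bZ$-module, and its formation commutes with base change.
\end{theorem}
\begin{proof}
The scheme $X_P$ is regular and connected. So every $H\in D(X_P)$ is a perfect complex, and has a rank $\rk H\in\bZ$ which is additive in triangles. The composite of the identity section and the trace,
$$\cO\to H^\vee\otimes H\to\cO,$$
is multiplication by $\rk H$.

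By Proposition \ref{prop-S}(ii) and \eqref{eq-line}, the object $\cO=\Psi(\cO(-\rho))$ lies in the triangulated subcategory generated by $\Psi(\cS)$. Hence there are $H_1,\dots,H_r\in\Psi(\cS)$ and integers $c_1,\dots,c_r$ with $\sum_t c_t\rk H_t=1$. It follows that $\cO$ is a direct summand of $\bigoplus_tH_t^\vee\otimes H_t$. Therefore $H^i(X_P,\cO(\lambda))$ is a direct summand of
$$\bigoplus_t\Hom(H_t,H_t\otimes\cO(\lambda)[i]),$$
which vanishes for $i>0$ by Proposition \ref{prop-ext}.

The group $H^0(X_P,\cO(\lambda))$ is torsion free and graded, with finitely generated components. So it is free. The assertions over $R$ follow from
$$R\Gamma(X_{P,R},\cO(\lambda))=R\Gamma(X_P,\cO(\lambda))\otimes^L_\bZ R.\qedhere$$
\end{proof}

\begin{remark}
Let $H$ be a connected reductive group over any field, and $Q$ a (smooth) parabolic subgroup. Over an algebraic closure, $H/Q$ is one of the varieties $G/P$. So Theorem \ref{thm-van} applies to every nef line bundle on $H/Q$.
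\end{remark}

\section{Tilting bundles}\label{sec-tilt}
The objects of the previous section also describe the whole derived category. A vector bundle $\cG$ on a scheme is called a \emph{tilting generator} if $\Ext^i(\cG,\cG)=0$ for $i>0$, and $R\Hom(\cG,F)\neq0$ for every nonzero complex $F$ with quasi-coherent cohomology.

\begin{theorem}\label{thm-tilt}
There is a $G\times\mathbf G_m$-equivariant vector bundle $\cG$ on $X_P$, defined over $\bZ$, with the following properties. Put $A=\End(\cG)$.

$\mathrm{(i)}$ For every commutative ring $R$, the bundle $\cG_R$ is a tilting generator on $X_{P,R}$, and $\Ext^i(\cG_R,\cG_R\otimes\cO(\lambda))=0$ for all $i>0$ and $\lambda\in\Lambda_P^+$.

$\mathrm{(ii)}$ The algebra $A$ is free over $\bZ$ and finite over $S(\Lg)$, and $\End(\cG_R)=A\otimes R$.

$\mathrm{(iii)}$ For every field $\tk$, the algebra $A_\tk$ has finite global dimension, and $R\Hom(\cG_\tk,-)$ is an equivalence from $D(X_{P,\tk})$ to the bounded derived category of finitely generated right $A_\tk$-modules.
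\end{theorem}
\begin{proof}
Choose $\lambda_0\in\Lambda_P^+$ giving an embedding $G/P\subset\mathbb P^r$. Then $X_P$ is closed in $\mathbb P^r\times\Lg^*$. By Beilinson's resolution of the diagonal, the line bundles $\cO(n\lambda_0)$ with $0\leq n\leq r$ generate the derived category of quasi-coherent sheaves on $X_P$, and they continue to do so after any base change.

By Proposition \ref{prop-S}(ii) and \eqref{eq-line}, these line bundles lie in the triangulated subcategory generated by finitely many objects of $\Psi(\cS)$. Let $\cG$ be the direct sum of those objects. It is a generator after any base change. All the kernels used to construct it are $G\times\mathbf G_m$-equivariant, so $\cG$ lifts to the equivariant derived category. By Proposition \ref{prop-ext},
\begin{equation}\label{eq-pos}
H^i(X_P,\cG^\vee\otimes\cG\otimes\cO(\lambda))=0\qquad\text{for }i>0\text{ and }\lambda\in\Lambda_P^+.
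\end{equation}

We claim that $\cG$ is a shift of a vector bundle. Take $\lambda=n\lambda_0$ with $n\gg0$ in \eqref{eq-pos}. Since $X_P$ is projective over $\Lg^*$, Serre's theorems show that $\cG^\vee\otimes\cG$ has no cohomology sheaves in positive degrees. So for each point $x$, the derived fibre $\cG_x^\vee\otimes\cG_x$ has no cohomology in positive degrees. This forces $\cG_x$ to be concentrated in at most one degree. It is nonzero because $\cG$ is a generator. Thus the perfect complex $\cG$ is a shifted vector bundle near $x$. The shift is constant, as $X_P$ is connected, and we normalize it to be $0$.

The algebra $A$ is torsion free and graded, and it is finite over $S(\Lg)$ because $\pi_P$ is proper. Hence it is free over $\bZ$. Parts (i) and (ii) now follow from \eqref{eq-pos} by base change, as in Theorem \ref{thm-van}. Part (iii) holds for any tilting generator on a smooth variety which is projective over an affine variety; see \cite[Theorem 7.6]{HV}.
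\end{proof}

\section{Singularities and Springer maps}\label{sec-sing}
We finish with some consequences over an algebraically closed field $\tk$ of arbitrary characteristic.

\subsection{}
Let $\bar X_P=\Spec H^0(X_P,\cO)$. The map $\pi_P$ factors as a projective morphism $\nu:X_P\to\bar X_P$ followed by a finite morphism $\bar X_P\to\Lg^*$.

\begin{proposition}\label{prop-rat}
$\mathrm{(i)}$ For $\lambda\in\Lambda_P^+$, the graded character of the $G$-module $H^0(X_P,\cO(\lambda))$ is the same as in characteristic $0$.

$\mathrm{(ii)}$ The variety $\bar X_P$ is normal and Gorenstein, the map $\nu$ is birational, and $R^i\nu_*\cO_{X_P}=R^i\nu_*\omega_{X_P}=0$ for $i>0$.

$\mathrm{(iii)}$ If the degree of $\pi_P$ over its image is invertible in $\tk$, then the normalization of $\pi_P(X_P)$ is Cohen--Macaulay.
\end{proposition}
\begin{proof}
Part (i) follows from the base change statement in Theorem \ref{thm-van}. In characteristic 0 the map $\pi_P$ is generically finite, by Richardson's theorem. Comparing Hilbert series, we see that $\dim\bar X_P=\dim X_P$ over any $\tk$; call this number $n$. Since $H^0(X_P,\cO)$ is the coordinate ring of $\bar X_P$, the variety $\bar X_P$ is normal and $\nu$ is birational.

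The canonical bundle of $X_P$ is trivial, so Theorem \ref{thm-van} gives both vanishing statements. By Grothendieck duality, the dualizing complex of $\bar X_P$ is
$$R\mathcal{H}om(\nu_*\cO_{X_P},\omega^\bullet_{\bar X_P})\cong\nu_*\omega_{X_P}[n]\cong\cO_{\bar X_P}[n].$$
This proves (ii). Under the assumption of (iii), the trace makes the coordinate ring of the normalization a direct summand of $\tk[\bar X_P]$, which is a maximal Cohen--Macaulay module over it.
\end{proof}

\begin{remark}
In small characteristic it is necessary to use $\bar X_P$ rather than the image of $\pi_P$. For $G=Sp(2)$ in characteristic 2, the space $\Lg^*$ consists of the binary quadratic forms \cite[Section 2]{X1}, and the nilpotent elements are the squares of linear forms. They form a plane, over which the quadric cone $\bar X_B$ is purely inseparable of degree $2$. We make no assertion about the normality of $\pi_P(X_P)$ in general, or about Frobenius splittings of $X_P$.
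\end{remark}

\subsection{}
Let $\varphi':X'\to\Lg^*$ be the projection. The following is a coherent counterpart of the description of $\varphi'_!\bar{\mathbb Q}_l$ in \cite[Section 5]{X1}.

\begin{proposition}
We have $H^i(X',\cO(\lambda))=0$ for $i>0$ and $\lambda$ dominant. The ring $H^0(X',\cO)$ is a free $\tk[\Lg^*]$-module of rank $|W|$.
\end{proposition}
\begin{proof}
The $B$-module $S^n(\Lg/\Ln)$ has a filtration with quotients $S^r(\Lt)\otimes S^{n-r}(\Lg/\Lb)$, where $B$ acts trivially on $\Lt$. So the vanishing follows from Theorem \ref{thm-van}.

The variety $X'$ has trivial canonical bundle and the same dimension as $\Lg^*$. Put $M=H^0(X',\cO)$. Duality for $\varphi'$ gives $R\Hom_{\tk[\Lg^*]}(M,\tk[\Lg^*])\cong M$. Thus $M$ is projective, hence free because it is graded. By the vanishing, its Hilbert series is independent of the characteristic. So its rank equals the degree of $\varphi'$ in characteristic 0, which is $|W|$.
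\end{proof}

\begin{corollary}
Let $D_L$ be the sheaf of crystalline differential operators on a line bundle $L$ over $G/P$. Then $H^i(G/P,D_L)=0$ for $i>0$, and $\gr H^0(G/P,D_L)=\tk[\bar X_P]$.
\end{corollary}
\begin{proof}
The quotients of the order filtration of $D_L$ are the bundles $S^n\cT$. These have no higher cohomology by Theorem \ref{thm-van}.
\end{proof}

\end{document}
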